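\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

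\title[Bose gases in 2D]{Bose gases in 2D: finite-time blow-up for hard disks and global solutions for grazing collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two dimensions there is no critical mass for Bose-Einstein equilibria, and the Fokker-Planck model for bosons has global bounded solutions. We ask whether this remains true for the two spatially homogeneous kinetic equations which that model imitates. For the Boltzmann-Nordheim equation with hard disks it is false. Arbitrarily close in $L^1$ to any equilibrium there are continuous initial data whose solutions blow up in an arbitrarily short time, with uniform Gaussian tails and without forming a Dirac mass. The mechanism is an infinite cascade of needle-shaped clusters of velocities. For the Landau equation for bosons, with Maxwellian or hard potentials, it is true: all bounded, rapidly decaying data give global solutions, which are uniformly bounded and converge to equilibrium.
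\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The kinetic theory of bosons goes back to Nordheim and to Uehling and Uhlenbeck, who enhanced the rate of each collision according to the occupation of its final states. For a spatially homogeneous gas of hard spheres this leads to the \emph{Boltzmann-Nordheim equation} for $f=f(t,v)\ge0$,
\begin{equation}\label{BN}
\p_tf=\int_{\R^d}\int_{\mathbb S^{d-1}}|(v-v_*)\cdot\omega|\,\big[f'f_*'(1+f+f_*)-ff_*(1+f'+f_*')\big]\dd\omega\dd v_*,
\end{equation}
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. When grazing collisions dominate, its place is taken by the \emph{Landau equation for bosons}
\begin{equation}\label{LB}
\p_tf=\dv\int_{\R^d}\mathsf a(v-v_*)\big[f_*(1+f_*)\nabla f-f(1+f)\nabla f_*\big]\dd v_*,
\end{equation}
with $\mathsf a(u)=|u|^\gamma(|u|^2\,\mathrm{Id}-u\otimes u)$. Both equations conserve mass, momentum and energy, and their regular equilibria are the Bose-Einstein distributions $(\kappa e^{\beta|v-\bar v|^2}-1)^{-1}$, $\kappa>1$. A much simpler model with equilibria of this form is the Fokker-Planck equation of Kaniadakis and Quarati,
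\begin{equation}\label{KQ}
\p_tf=\Delta f+\dv\big(vf(1+f)\big).
\end{equation}

In dimension $3$ the regular equilibria of a given temperature carry a bounded amount of mass, and this is reflected in the dynamics. Toscani \cite{T} proved that solutions of \eqref{KQ} may blow up, and Hopf \cite{H} followed the radial ones through condensation. For radial solutions of \eqref{BN}, finite-time blow-up and condensation are due to Escobedo and Vel\'azquez \cite{EV}; see also Lu \cite{Lu}. Without symmetry, local solutions were built by Briant and Einav \cite{BE}, and global ones at high temperature by Li and Lu \cite{LL}.

In dimension $2$ there is a smooth equilibrium for every mass and energy, so thermodynamics gives no reason for a singularity. Ca\~nizo, Carrillo, Lauren\c{c}ot and Rosado \cite{CCLR} confirmed this for \eqref{KQ}. By a Hopf-Cole transformation and a comparison principle they showed that solutions are global and bounded, and converge to equilibrium. Neither tool is available for \eqref{BN} or \eqref{LB}. For hard disks, Lu and Zhang \cite{LZ} constructed global radial measure solutions and proved their strong convergence to the regular equilibrium, which rules out condensation as $t\to\infty$. The two-dimensional theories of bounded solutions (\cite{BE} for Maxwellian kernels, \cite{AN} for truncated kernels in a slab) leave open the alternative between global existence and explosion in $L^\infty$. For \eqref{LB} the linearized problem is studied in \cite{Le}. The large-data theory that we know of concerns fermions \cite{Ba}, where the bound $f\le1$ is automatic.

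We work in dimension $2$ and show that the two equations behave in opposite ways.
\begin{itemize}
\item Solutions of \eqref{BN} with continuous data can blow up in finite time. This happens arbitrarily close in $L^1$ to every equilibrium, whatever its temperature, and no mass concentrates at the singularity (Theorem~\ref{thm:blowup}).
\item For $0\le\gamma\le1$, every bounded and rapidly decaying datum gives a unique global solution of \eqref{LB}, which is uniformly bounded and converges to equilibrium (Theorem~\ref{thm:landau}). This includes the data which blow up under \eqref{BN}.
\end{itemize}

The blow-up rests on the following mechanism. The four velocities of a collision are the vertices of a rectangle. Suppose that $f$ has height $A$ on two perpendicular \emph{needles} of length $\ell$ and width $w\approx\ell^2$. Where their axes cross, the term $f'f_*'(1+f)$ amplifies $1+f$ at a rate $A^2\ell^2w$. Since the kernel vanishes with the relative velocity, collisions inside a needle destroy it only at the smaller rate $A^2\ell w^2$, so the amplification can be enormous. We print on each needle a faint pseudo-random pattern of parallel stripes. The amplification rate then contains the autocorrelation of the pattern, which has a single sharp peak. Its exponential is a new needle, much smaller and much higher than its parents. Four needles in a pinwheel produce in this way a smaller pinwheel, whose stripes were present in the initial datum:
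\[
\text{needles of level }k\ \xrightarrow{\ \text{stripes}\ }\ \text{peak of the gain rate}\ \xrightarrow{\ \exp\ }\ \text{needles of level }k+1 .
\]
Each level acts about $k^2$ times faster than the previous one, so the whole cascade takes a finite time. Generations of resonant rectangles were used by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} to obtain norm growth for the cubic Schr\"odinger equation. Blow-up through infinitely many layers, each amplifying the next, appears in the work of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} on the Euler equations. We borrow these two general ideas.

Section~\ref{sec:data} states the blow-up theorem and describes the initial data. In Section~\ref{sec:coll} we isolate the few collisions that matter, and in Section~\ref{sec:cascade} we analyze them. The proof is concluded in Section~\ref{sec:end}. Section~\ref{sec:landau} treats the Landau equation and can be read independently.

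\section{Blow-up for hard disks}\label{sec:data}

We identify $\R^2$ with $\mathbb C$ and write $\jv=(1+|v|^2)^{1/2}$. The rectangles with a vertex at $v$ are given by
\[
v_1=v+ae^{i\theta},\qquad v_2=v+ibe^{i\theta},\qquad v_3=v_1+v_2-v .
\]
Put $\phi_m=\phi(v_m)$ and $[\Phi](v)=\int_0^\pi\int_{\R^2}(|a|+|b|)\,\Phi\dd a\dd b\dd\theta$, and define
\[
G(\phi,\phi')=[\phi_1\phi'_2],\qquad J(\phi,\phi')=[\phi_1\phi'_3],\qquad S(\phi,\phi',\phi'')=[\phi_1\phi'_2\phi''_3].
\]
After symmetrization in $v_1$ and $v_2$, equation \eqref{BN} reads
\begin{equation}\label{eq}
\p_tf=G(f,f)(1+f)+S(f,f,f)-\big(2J(f,f)+[f_3]\big)f .
\end{equation}

\begin{lem}[Local solutions]\label{lem:local}
Let $f_0$ be continuous, with $0\le f_0\le Ce^{-2\beta|v|^2}$ for some $\beta>0$. There is a maximal $T^*\in(0,1]$ and a unique continuous solution of \eqref{eq} such that $e^{\beta(2-t)|v|^2}f$ is bounded on $[0,T]\times\R^2$ for all $T<T^*$. If $T^*<1$, this function is unbounded on $[0,T^*)\times\R^2$. The solution is non-negative, conserves mass, momentum and energy, and keeps the rotational symmetries of $f_0$.
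\end{lem}

\begin{proof}
The function $g=e^{-\beta(2-t)|v|^2}$ satisfies $g_1g_2=gg_3$ and $[g_3]\le C\jv$. Hence the right-hand side of \eqref{eq} is locally Lipschitz from $gL^\infty$ to $\jv gL^\infty$. Moreover $\int_{t_0}^t\jv g\dd t'\le C\sqrt{t-t_0}\,g(t)$, so the contraction principle applies. To get $f\ge0$, replace $f$ by $|f|$ on the right-hand side, except in the last factor. The other properties follow from the symmetries of the integral and from uniqueness.
\end{proof}

\begin{thm}[Blow-up for hard disks]\label{thm:blowup}
Let $f^\flat\in\mathcal C^1(\R^2)$ be non-negative, with $f^\flat(iv)=f^\flat(v)$ and $f^\flat+|\nabla f^\flat|\le Ce^{-2\beta|v|^2}$. Let $\delta>0$ and $1\le p<3/2$. There is a continuous function $\phi\ge0$, smooth away from the origin, with support in $\{|v|\le\delta\}$ and $\|\phi\|_p\le\delta$, such that the solution of \eqref{BN} with datum $f^\flat+\phi$ has the following properties.
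\begin{enumerate}
\item $T^*\le\delta$, and for all $q\in(3/2,\infty]$ and all $m\ge0$,
\[
(T^*-t)^m\|f(t)\|_q\to\infty\quad\text{as }t\to T^* .
\]
\item The function $\sup_{t<T^*}f(t,\cdot)$ belongs to $L^q$ for $1\le q<3/2$. It is bounded by a Gaussian outside any neighborhood of the origin.
\end{enumerate}
\end{thm}

\begin{rem}
One may take for $f^\flat$ the vacuum or, after a translation, any Bose-Einstein distribution. By (2) the solution is uniformly integrable, so no Dirac mass forms at time $T^*$. Our data are neither radial nor smooth at the origin. We make no claim about radial or smooth data.
\end{rem}

\subsection*{The sites}
Let $\mu\in(10,11)$ be transcendental and $z=1+(1+i)\mu$. The \emph{level} of a nonzero element of the field $\mathbb Q(i)(z)$ is the order of its pole at $z=0$, which may be negative.

\begin{lem}\label{lem:generic}
For almost every $\mu$ the following holds. Given a finite set $\Sigma$ of elements of level $0$, there is $C$ such that, if the levels of three distinct points of $\bigcup_kz^{-k}\Sigma$ have maximal difference $m\ge C$, then all angles of their triangle satisfy $|\cos|\ge C^{-m}$. Also $|\sin(2m\arg z)|\ge C^{-m}$ for all $m\ge1$.
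\end{lem}

\begin{proof}
There are countably many $\Sigma$. Fix one, and let $\mu$ range over a compact interval on which the elements of $\Sigma$ and the nonzero differences $x-z^{-j}y$ ($x,y\in\Sigma$, $j\ge0$) have no zeros or poles. This omits finitely many values of $\mu$. Note that $\frac{\mathrm d}{\mathrm d\mu}\arg z=-|z|^{-2}$. So if $\phi(\mu)$ has bounded logarithmic derivative and $|n|$ is large, the set where $|\cos\arg(\phi z^n)|\le m^{-4}$ has measure $O(m^{-4})$.

Scale the levels to $0\le n\le m$. If $n$ is large, one angle is close to $0$ and the other two have the form $\arg(\phi z^n)$. If $n$ is bounded, the scalar product of two sides is $Q+\operatorname{Re}(\phi z^{-m})+O(|z|^{-2m})$, where $Q$ and $\phi$ belong to a finite set of rational functions and are not both zero. For each $m$ there are $O(m)$ triangles, so the Borel-Cantelli lemma gives the first claim. The second is proved in the same way, using transcendence for small $m$.
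\end{proof}

Fix such a $\mu$. Given a large integer $k_0$, define for $k\ge k_0$
\[
\cN_k=\{\pm z^{-k},\pm iz^{-k}\},\qquad \cD_k=(2\mu+1)\cN_k,
\]
and let $\cN$, $\cD$ be the unions over $k$. The \emph{axis} of $x\in\cN$ is the line through $x$ spanned by the unit vector $e_x$ in the direction $(1+i)x/z$. A point $y\ne x$ \emph{faces} $x$ if $y-x\perp e_x$. The four points
\begin{equation}\label{rect}
x,\qquad zx,\qquad i(2\mu+1)x,\qquad izx
\end{equation}
are consecutive vertices of a rectangle. We call $zx$ and $izx$ the \emph{parents} of $x$, and $x$ their \emph{child}. The axes of the parents cross at $x$, and the axis of $x$ is tangent to the circle through \eqref{rect}.

\begin{lem}\label{lem:inc}
Let $x\in\cN_k$. The only other points of $\cN$ on its axis are its two children. No point of $\cN$ faces $x$. Exactly three points of $\cD$ face $x$, namely $i(2\mu+1)x$ and two points of $\cD_{k+1}$.
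\end{lem}

\begin{proof}
Scale $x$ to $z$. The axis is $\{\operatorname{Re}-\operatorname{Im}=1\}$ and the normal is $\{\operatorname{Re}+\operatorname{Im}=2\mu+1\}$. An incidence must hold identically in $\mu$. Now $\operatorname{Re}z^n\pm\operatorname{Im}z^n$ is a polynomial of degree at least $2$ if $n\ge2$, and tends to $0$ as $\mu\to\infty$ if $n<0$. Checking $n=0,1$ gives the points $1,-i$ on the axis and $(2\mu+1)\{1,i,iz\}$ on the normal.
\end{proof}

Let $\cE$ be the set of points $x_1+x_2-x_3\notin\cN\cup\cD$, where $x_1,x_2,x_3\in\cN\cup\cD$ form a triangle with a right angle at $x_3$. These points are nonzero. Indeed, otherwise $|x_3|^2=|x_1|^2+|x_2|^2$ would hold identically in $\mu$, and this fails at $\mu=0$. By Lemma~\ref{lem:generic}, $\cE$ is contained in finitely many orbits of multiplication by $z$, and its levels are at least $k_0-C$.

The points of $\cN\cup\cD\cup\cE$ are called \emph{sites}. We apply Lemma~\ref{lem:generic} to them. Since the axis and the normal of $x\in\cN$ each contain a second site, we obtain:
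\begin{itemize}
\item[(N)] Among sites of level at most $k$, each of the relations ``three sites form a right angle'', ``$y$ is on the axis of $x$'', ``$y$ faces $x$'' and ``$e_x\perp e_y$'' either holds exactly, or fails by an angle at least $C^{-k}$. If it holds, the levels involved differ by at most $C$. The last relation holds only for $y=\pm ix$.
\end{itemize}
Distinct sites satisfy $|x-y|\ge c\max(|x|,|y|)$. The axis and the normal of $x$ stay at distance at least $c|x|$ from the origin.

\subsection*{The initial datum}
Set
\begin{gather*}
L_k=k^2\sqrt{\log k},\qquad r_k=e^{-L_k},\qquad n_k=r_{k-1}/r_k,\qquad \Pi_k=L_2L_3\cdots L_k,\\
P_k=e^{k(\log k)^{0.6}},\qquad U_k=e^{k(\log k)^{0.7}},\qquad \Theta_k=e^{k(\log k)^{0.8}},\\
\eps_k=k^{-1/10},\qquad p_k=\eps_kL_k^{1/2}|z|^kr_kr_{k+1},\qquad \lambda=1+1/\mu .
\end{gather*}
Each of the sequences $2^k,\ n_k,\ P_k,\ U_k,\ \Theta_k,\ \Pi_k,\ 1/r_k$ dominates every power of the preceding one, and $\Pi_k=k^{(2+o(1))k}$.

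Constants, including those in $\lesssim$ and $\asymp$, may depend on $\mu$ and $f^\flat$ but not on the levels or on $k_0$. All statements are for $k_0$ large enough. We write $X\la Y$ for $X\le k^{Ck}Y$, where $k$ is the largest level involved. Note that $k^{Ck}=r_k^{-o(1)}$. The symbol $O(k^{-\infty})$ means $O(k^{-m})$ for every $m$. The index $k$ is dropped when it is clear.

For a site $x$ of level $k$ put $s=|v-x|$ and $B_x=\{s<r_k^{1/3}\}$. These discs are disjoint. For $x\in\cN_k$ write $v=x+(\xi+i\zeta)e_x$ and let
\[
Z_x=\{|\xi|\le P_kr_k,\ |\zeta|\le P_k^3r_k^2\}.
\]
Let $Z_x'$ be the concentric rectangle of half the size. Let $\psi_x$ be a fixed smooth cutoff, rescaled so that $\one_{Z_x'}\le\psi_x\le\one_{Z_x}$. For the other sites put $Z_x=\emptyset$. The next lemma provides the stripes.

\begin{lem}\label{lem:code}
There is an even, non-negative $\varkappa\in\mathcal C_c^\infty(\R)$ with $\varkappa(0)-\varkappa(\tau)\asymp\min(\tau^2,1)$, and there are smooth $\chi_k:\R\to[-1,1]$ with $|\chi_k'|\le C$, such that for all intervals $I\subset[-P_k,P_k]$ and all $|\tau|\le P_k$,
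\[
\Big|\int_I\chi_k\Big|+\Big|\int_I\chi_k(y)\chi_k(\lambda y+\tau)\dd y-|I|\varkappa(\tau)\Big|\le Ck(1+|I|)^{1/2}.
\]
\end{lem}

\begin{proof}
Take a nonzero $\varphi\in\mathcal C_c^\infty(0,1)$ with $0\le\varphi\le1$. Let $\varsigma(y)=\sum_n\pm\varphi(y-n)$, with independent uniform signs, and $\chi_k(y)=\frac12(\varsigma(y)+\varsigma(y/\lambda))$. The product $\chi_k(y)\chi_k(\lambda y+\tau)$ has four terms. The integral of $\frac14\varsigma(y)\varsigma(y+\tau/\lambda)$ has mean $|I|\varkappa(\tau)+O(1)$, where $\varkappa(\tau)=\frac14\int\varphi(y)\varphi(y+\tau/\lambda)\dd y$. In the other three terms the two arguments have different slopes, so their integrals have mean $O(1)$.

Each integral depends on $O(1+|I|)$ signs, and changes by $O(1)$ when one of them is flipped. By the bounded differences inequality \cite{McD}, it deviates from its mean by more than $k(1+|I|)^{1/2}$ with probability at most $2e^{-ck^2}$. It suffices to let $\tau$ and the ends of $I$ run over a grid of mesh $1/P_k$, which gives only $P_k^C$ conditions.
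\end{proof}

Put $\ell_k=r_k$ for $k\le k_0$ and $w_{k_0}=|z|^{k_0}r_{k_0-1}r_{k_0}$. Define $A_{k_0}$ by $A_{k_0}^2\ell_{k_0}^2w_{k_0}=\Pi_{k_0}$. Our datum is
\begin{equation}\label{datum}
\begin{split}
f_0=f^\flat&+\sum_{x\in\cN_{k_0}}A_{k_0}e^{-\xi^2/\ell_{k_0}^2-\zeta^2/w_{k_0}^2}\big(1+\eps_{k_0}\chi_{k_0}(\zeta/p_{k_0})\big)\psi_x\\
&+\sum_{k>k_0}\sum_{x\in\cN_k}\eps_k\big(1+\chi_k(\zeta/p_k)\big)\psi_x .
\end{split}
\end{equation}
The function $f_0-f^\flat$ is continuous because $\eps_k\to0$, and $\|f_0-f^\flat\|_p^p\la r_{k_0}^{3-2p}$. From now on $f$ is the corresponding solution. It is invariant under $v\mapsto iv$, so the four needles of each level are congruent.

\section{The collision integrals}\label{sec:coll}

Fix $g=C_0e^{-\beta(2-t)|v|^2}$ with $f^\flat\le g/4$. We split $f$ into \emph{pieces}. These are the \emph{needles} $F_x=f\one_{Z_x}$, the \emph{halos} $H_x=(f-g)_+\one_{B_x\setminus Z_x}$, and the remainder, which lies between $0$ and $g$ and is called the \emph{background}.

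For $x\in\cN_k$ and $d=i(2\mu+1)x$ define
\[
\Gamma_x=2G(F_{zx},F_{izx}),\qquad S_x=2S(F_{zx},F_{izx},f),\qquad D_d=2S(F_{zx},F_{izx},F_x),
\]
all three being zero if $k=k_0$. The function $\Gamma_x$ is the amplification rate. Define also
\begin{gather*}
K_x=2\sum_{d'}(G-J)(F_x,H_{d'})-2\sum_{x'}J(F_{x'},F_{x''}),\\
\cL_x\phi=2S(F_x,\phi,F_x)-2J(F_x,F_x)\,\phi .
\end{gather*}
Here $d'$ runs over the three points of $\cD$ facing $x$, $x'$ runs over the children of $x$, and $x''$ is the other parent of $x'$. The operator $\cL_x$ generates a jump process with jumps of length at most $3P_kr_k$, so it obeys the maximum principle.

Fix $T<T^*$. For $k>k_0$ let
\[
\Lambda_k(t)=\int_0^t\Gamma_x(t',x)\dd t',\qquad A_k=e^{\Lambda_k},
\]
and let $t_k$ be the first time in $[0,T]$ at which $\Lambda_k=L_k$, or $T$ if there is none. Put $t_k=0$ for $k\le k_0$. Finally put $\alpha_k=r_k^2A_k$ for $k\ge k_0$ and $\alpha_k=1$ for $k<k_0$. For a site $x$ of level $k$ set
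\[
h_x=\vartheta_x\alpha_k\frac{r_k}{(r_k+s)^2}\one_{B_x},\qquad
\vartheta_x=\begin{cases}\Theta_k&x\in\cN,\\ U_k&x\in\cD,\\ r_k^{1/2}&x\in\cE.\end{cases}
\]
Let $\delta_k=k^{-m_*}$, where $m_*\ge10$ is a constant to be chosen in Lemma~\ref{lem:back}. In this section and the next we assume that, on $[0,T]$ and for all $k\ge k_0$,
\begin{gather}
\alpha_k^2\le P_k\Pi_k,\qquad T-t_k\le P_k/\Pi_k,\tag{H1}\label{H1}\\
f\le g+\sum_xh_x+\sum_k\sum_{x\in\cN_k}P_kA_k\psi_x,\tag{H2}\label{H2}\\
\int_0^T\sup_{B_x}|K_x|\dd t\le\delta_k\qquad(x\in\cN_k).\tag{H3}\label{H3}
\end{gather}
We will improve each of these bounds by a factor $2$.

By \eqref{H2} we have $F_x\le2P_kA_k$ and $H_x\le h_x$. The estimates of this section use only these majorants. From \eqref{H1}, and from $\alpha_k\le r_k$ for $t<t_k$, we get $\alpha_k\la1$, $\Lambda_k\le3L_k$ and
\begin{equation}\label{time}
\int_0^T\alpha_k^2\le2P_k^2,\qquad
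\int_{t_{k-1}}^T\alpha_j^2+\int_0^T\alpha_k(1+\alpha_j)\le k^{-k/40}\quad\text{if }j\le0.96k .
\end{equation}

In $G(\phi,\phi')$, $J(\phi,\phi')$ or $J(\phi',\phi)$ we may take the vertex carrying $\phi$ as a variable of integration, as in Carleman's representation. The vertex carrying $\phi'$ then runs along a curve. This is a line in the first two cases, and the circle with diameter $[v,v_3]$ in the third. If $\cR(\phi,\phi')$ denotes the sum of the three integrals, we obtain
\begin{equation}\label{carl}
\cR(\phi,\phi')\lesssim I\phi\cdot\sup_{\text{curves}}\int\phi',\qquad I\phi(v)=\int\phi(u)\big(1+|u-v|^{-1}\big)\dd u
\end{equation}
for non-negative functions supported in the unit disc. Likewise $\cR(\phi,g)\lesssim I\phi$. For a piece $\phi$ at a site $x$ of level $k$, direct integration gives
\begin{equation}\label{piece}
I\phi\le P^C\vartheta\alpha_k\frac r{r+s},\qquad \int_{\text{curve}}H_x\lesssim\vartheta_x\alpha_k,\qquad \int_{\text{curve}}F_x\le\frac{P^C\alpha_k}{r+\omega}.
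\end{equation}
Here $|v|\le3$, and $\vartheta=1$ for a needle and $\vartheta=\vartheta_x$ for a halo. For $|v|\ge3$ the first bound holds with $s$ replaced by $1$. The last integral is over the part of the curve which makes an angle at least $\omega$ with the axis.

\begin{lem}[Pairs]\label{lem:pair}
Let $\phi$ be a piece at a site $x$ of level $k$. Let $\phi'$ be the background or a piece of level $j\le k$.
\begin{enumerate}
\item If $\phi'$ is the background or $j<k/10$, then $\cR(\phi,\phi')\le r_k^{1/2}+\Theta_k^C\alpha_k(1+\alpha_j)\one_{B_x}$.
\item If $j\ge k/10$, each of the three integrals is $\la r_j^{1/4}$, apart from the following exceptions. In each of them $y\in\cN_n$ and $s=|v-y|$.
\begin{itemize}
\item[(E0)] $J(F_y,F_y)\le P_n^C\alpha_n^2$. This integral is still $\la r_n^{1/4}$ on the disc of any site of level at least $n/1000$ which does not face $y$.
\item[(E1)] On $B_y$, $\Gamma_y\le P_n^C\alpha_{n-1}^2$.
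\item[(E2)] On $B_y$, each integral in $K_y$ is at most $U_n^C\alpha_n(\alpha_n+\alpha_{n+1})r_n/(r_n+s)$. For those involving two needles, $U_n$ can be replaced by $P_n$.
\end{itemize}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Curve integrals of $\phi'$ are at most $r_k^{-1/50}$, which gives the bound outside $B_x$. For $v\in B_x$ and $\phi'$ at a site, the circles do not reach that site. The lines pass through $B_x$, close to the origin, so they cross a needle of level $j$ at an angle at least $c$. Now use \eqref{carl} and \eqref{piece}.

(2) \emph{Two pieces at the same site.} Without the weight $|a|+|b|$, each integral is at most $\int_0^\pi X\phi(\theta)X\phi'(\theta+\frac\pi2)\dd\theta$, where $X\phi(\theta)$ is the largest integral of $\phi$ over a line of direction $\theta$. By \eqref{piece},
\begin{equation}\label{unw}
\text{the unweighted integrals of two pieces at the same site are }\la1 .
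\end{equation}
For $|v-x|\le3r^{1/3}$ the weight is $O(r^{1/3})$. For other $v$, $G$ vanishes, and $J\la r^{2/3}$ by \eqref{carl} if one piece is a halo. The first bound in (E0) follows by integrating over circles. The second follows by integrating over lines, which are transversal to the needle by (N).

\emph{Two sites, and $v$ within $r_j^{1/4}$ of one of them.} Call that site $y$ and the other $y'$. The vertex in $B_y$ is adjacent to $v$. When the vertex in $B_{y'}$ is fixed, it moves in a direction which differs from $(y-y')^\perp$ by $\la r_j^{1/4}$. By (N) the integral is $\la r_j$, unless the piece at $y$ is a needle and $y'$ faces $y$. In that case it is $\la r^{1/2}$ if $y'\in\cE$. If $y'\in\cD$, we fix instead the vertex in the needle. This gives (E2) on $B_y$, and $\la r^{2/3}$ outside.

\emph{Two sites, and $v$ at distance at least $r_j^{1/4}$ from both.} Now $I\phi+I\phi'\la r_j^{3/4}$. So we only need to consider two needles, and those rectangles for which both curves make an angle at most $r_j^{1/2}$ with the corresponding axis.

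For $G$, the two axes are then perpendicular by (N), and $v$ is within $Cr^{1/2}$ of their intersection. This is (E1). For $J$, the site at $v_1$ lies on the axis of the site at $v_3$, so it is its child by Lemma~\ref{lem:inc}. The angle at $v_1$ between the circle and the chord $v_1v_3$ is $\arctan(b/a)$, and the circle through \eqref{rect} is tangent to the axis of the child. Hence, if $v$ is at distance $s\ge P^Cr$ from the other parent, the circle crosses the child at an angle at least $C^{-k}\min(s,1)$. This gives (E2) on the disc of the other parent, and the required bound elsewhere.
\end{proof}

By (E1), $\Lambda_{k+1}\le P_k^C\alpha_k^2$. Consequently the times $t_k$ are nondecreasing, and
\begin{equation}\label{order}
\alpha_{k+1}\la\alpha_k,\qquad A_k\le e\ \text{ for }t<t_{k-1}.
\end{equation}

From now on $\varrho_k(t)$ denotes any function with $0\le\varrho_k\la1$ and $\int_0^T\varrho_k\le\Theta_k^{-1/2}$. We call a term \emph{negligible} if its modulus is at most $C\jv g+\sum_x\varrho_kh_x$, where $k$ is the level of $x$.

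\begin{prp}[Reduced equation]\label{prp:red}
We have
\begin{equation}\label{red}
\p_tf=\sum_{y\in\cN}\cL_yf+\sum_{x\in\cN}\one_{B_x}\big(\Gamma_x(1+f)+S_x+K_xf\big)+\sum_{d\in\cD}D_d+Vf+R,
\end{equation}
where $R$ is negligible and $|V|\le C\jv+\sum_x\varrho_k\one_{B_x}$. Moreover:
\begin{enumerate}
\item On $B_x$, $(S_x-C\Gamma_x)_+$ is negligible. For $d\in\cD_k$, $D_d\le P_k^C\alpha_{k-1}^2h_d/U_k$.
\item The sum of the terms $S(F_y,\phi,F_y)$, over $y\in\cN_j$ and over the pieces $\phi$ at sites of level at least $j/1000$ which do not face $y$, is negligible.
\item If $x$ has level $k$, then on $[0,t_{10k}]\times B_x$ the first sum in \eqref{red} can be restricted to those $y$ which $x$ faces.
\end{enumerate}
\end{prp}

\begin{proof}
Expand \eqref{eq} in pieces. By Lemma~\ref{lem:pair} and \eqref{time}, the terms with a factor $f(v)$ give $\Gamma_xf$, $K_xf$, $Vf$ and the loss parts of the $\cL_y$. It remains to treat $S(f,f,f)$ and $G(f,f)$. We regard the latter as a triple whose third factor is bounded, like the background.

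If $|v|\ge3$, one of $v_1,v_2$ carries the background. The identity $g_1g_2=gg_3$ then extracts a factor $g(v)$, and what is left is $O(\jv)$ by Lemma~\ref{lem:pair}. So let $|v|\le3$. There are polynomially many triples of levels at most $k$. It therefore suffices to bound each term by $r^c+\varrho h_x$, with $r$ belonging to its highest level and $\int\varrho\le\Theta^{-2/3}$. We use two facts without further comment. A term $\la r/(r+s)^2$ is at most $r^{1/4}$ outside $B_x$, and
\begin{equation}\label{weak}
r^{-1/10}\vartheta_x\alpha_k\frac r{r+s}\le r^{1/5}(1+h_x).
\end{equation}

\step{Step 1: Distant levels.} Let $k$ be the highest level in the triple. If both other factors are background or have level below $k/10$, each is at most $r_k^{-1/40}g$. Then \eqref{carl} and \eqref{weak} apply.

Suppose next that the middle level is at least $k/10$, and the last factor is background or has level below $k/1000$. That factor is at most $r_k^{-10^{-5}}$, and we apply Lemma~\ref{lem:pair}(2) to the other two. The exception (E0) belongs to $\cL_y$. In (E1) and (E2) all four vertices are within $C|z|^{-k}$ of the origin, so the last factor is the background. Then (E1) gives $\Gamma_x$ and a part of $S_x$ bounded by $C\Gamma_x$, while (E2) is negligible by \eqref{weak}.

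In the remaining steps all levels are within a factor $1000$ of each other, so (N) applies to the discs.

\step{Step 2: One site.} For three needles the weight is at most $CPr$. By \eqref{unw} the term is at most $P^C\alpha_k^3r^{-1}\one_{s\le CPr}\le P^C\Theta^{-1}\alpha_k^2h_x$. If there is a halo, let $s'\ge s/3$ be the largest distance from $v_1,v_2,v_3$ to the site. The weight is at most $4s'$, and some halo factor is $\la\vartheta_x\alpha_kr/(r+s')^2$. We conclude by \eqref{unw} and \eqref{weak}.

\step{Step 3: Two sites.} Up to symmetry, $v_1$ carries a piece $\phi$ at a site $x$ of level $k$, and $v_2,v_3$ carry pieces $\phi',\phi''$ at a site $y$ of level $j$. If $\phi',\phi''$ are needles and $x$ faces $y$, the term belongs to $\cL_y$ and we leave it aside. Otherwise, since $|v_2-v_3|=|a|$,
\[
\phi'_2\phi''_3\le P_j^C\vartheta\alpha_j\,\pi(a)\,(\phi'_2+\phi''_3),\qquad \pi(a)=\frac\eta{(\eta+|a|)^2}.
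\]
Here $\eta=r_j$ and $\vartheta=\vartheta_y$ if a halo is present. For two needles $\eta=r_j^2$ and $\vartheta=1$, because $v_2-v_3$ is transversal to the axis of $y$. Write $r=r_k$ and $s=|v-x|$.

Suppose $\eta\ge r^{0.9}$. Then $j\le0.96k$. Fix $v_1$; the lines cross $Z_y$ at an angle at least $c$. Since $\pi(a)\le1/(r+|a|)$, the term is at most
\[
\Theta^C\alpha_j^2\int\frac{\phi(u)\dd u}{|u-v|(r+|u-v|)}\le\Theta^C\alpha_j^2\,\vartheta_x\alpha_k\frac r{(r+s)^2}.
\]
For $t<t_{k-1}$ this is below $r^{1/2}$ by \eqref{order}. For $t\ge t_{k-1}$ it is negligible by \eqref{time}.

Suppose $\eta<r^{0.9}$, so that $r_j\le r^{0.45}$. Fixing the vertex in $B_y$, we bound the term by $P_j^C\vartheta^2\alpha_j^2r_j\sup\int_{\text{curve}}\phi\,\pi(a)$. There are three cases.
\begin{itemize}
\item If $\phi$ is a halo, the curve integral is $\lesssim\vartheta_x\alpha_k(r+\eta)/(r+s)^2$. On $B_x$ the term is $\la r^{0.35}h_x$.
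\item If $\phi$ is a needle and $y$ does not face $x$, the curve is transversal to the needle. Its integral is at most $P^C\alpha_k\min(r^{-2},\eta^{-1})$, and at most $P^C\alpha_k\eta/s^2$ for $s\ge4Pr$. This gains a power of $r$ over $h_x$, unless $\eta=r_j^2$ and $s\le4Pr$. In that case $r_j\min(r^{-2},r_j^{-2})\le r^{-1}$, and the term is at most $P^C\Theta^{-1}\alpha_j^2h_x$.
\item If $\phi$ is a needle and $y$ faces $x$, then $y\notin\cN$ and $|j-k|\le C$. The curve integral is at most $P^C\alpha_k(r+s)^{-2}$, and the term is at most $U^C\Theta^{-1}\alpha_j^2h_x$ on $B_x$.
\end{itemize}

\step{Step 4: Three sites.} By (N) the sites $x_1,x_2,x_3$ form a right angle at $x_3$, and their levels differ by at most $C$. So $y=x_1+x_2-x_3$ is a site, and $v$ is close to it. Put $s=|v-y|$. The level of $y$ is at most the highest of the three levels. By \eqref{order}, the product of the three factors $\alpha$ is therefore $\la$ the factor $\alpha$ of $y$.

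If a halo is present, some halo factor is $\la r/(r+s)^2$. The integral of the other two factors is $\la r$, as in the proof of Lemma~\ref{lem:pair}, unless they are the two needles of (E1) or (E2). So the term is $\la r^{1/2}$ if one of the $x_m$ is in $\cE$, and $\la r^{1/2}h_y$ on $B_y$ otherwise. In the cases (E1) and (E2) the rectangle is \eqref{rect}, the halo sits at its vertex in $\cD$, and $y\in\cN_k$ for some $k$. On $B_y$ the term is then at most $U^C\Theta^{-1}(\alpha_{k-1}^2+\alpha_k^2+\alpha_{k+1}^2)h_y$.

Finally consider three needles. For fixed $v$, consider the map from $(\theta,a,b)$ to the transversal coordinates of $v_1,v_2,v_3$. At $v=y$, $v_m=x_m$, a kernel vector of its differential moves each $v_m$ along $(1+i)x_m/z$ and preserves the balance of momentum and energy. As $\operatorname{Re}((1+i)/z)\ne0$, the three vectors $(x_m,|x_m|^2)\in\R^3$ are then linearly dependent. So $0$ lies on the circle through the $x_m$, and $x_1\perp x_2$. Scale these two points to $1$ and $i$. Then $1/x_3$ lies on the line $\{\operatorname{Re}-\operatorname{Im}=1\}$, and $x_3=1/z$ by the proof of Lemma~\ref{lem:inc}. This term is $D_y$, and (E1) gives the bound claimed for it.

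In all other cases the differential is invertible. The needles confine $(\theta,a,b)$ to a ball of radius $\la r$, on which the map is affine up to an error $\la r^2$. So the domain of integration has measure $\la r^6$. The term is $\la\alpha\one_{s\le P^Cr}\la r^{1/2}h_y$.

\smallskip
This proves \eqref{red}, (1) and (2). For (3), suppose $x$ does not face $y\in\cN_j$. Then $J(F_y,F_y)\la r_j^{1/4}$ on $[0,t_{10k}]\times B_x$. This follows from (E0) if $j\le10k$, and from $\alpha_j\le r_j$ if $j>10k$. It controls the loss part of $\cL_yf$, and the gain from the background and from levels below $j/1000$. The gain from sites facing $y$ vanishes on $B_x$, and (2) covers the rest.
\end{proof}

\section{The cascade}\label{sec:cascade}

We first check that the stripes of level $k$ survive while the low levels are acting.

\begin{lem}\label{lem:early}
There is a time $\bar t_k\le t_{k-1}$ with $T-\bar t_k=O(k^{-\infty})$ such that, for $x\in\cN_k\cup\cD_k$,
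\[
f(\bar t_k)=c_xf_0+c_x'+O(k^{-\infty})\quad\text{on }B_x,
\]
with constants $c_x\asymp1$ and $0\le c_x'\lesssim1$.
\end{lem}

\begin{proof}
Let $n$ be the integer part of $\log k/(\log\log k)^{0.9}$. Then $\Theta_n=k^{o(1)}$ and $P_n/\Pi_n=O(k^{-\infty})$. If $n\le k_0$, take $\bar t_k=0$. Otherwise take $\bar t_k=t_n$, and consider $t<t_n$.

Let $\tilde f=f(t,\cdot+u)$ with $|u|\le2r_k^{1/3}$. This is again a solution. The translation changes the majorants in \eqref{H2} of level at most $n$ by $O(1)$. A piece of level $j>n$, translated or not, has $I\phi\la r_j^2$ by \eqref{order}, while curve integrals of pieces of level at most $j$ are $\la r_j^{-1}$. Thus Lemma~\ref{lem:pair} shows that $\varpi(t)=\sup_v\cR(f+\tilde f,f+\tilde f)$ satisfies $\int_0^{t_n}\varpi\le\Theta_n^C\le\sqrt k$.

By \eqref{datum}, $\|f_0\|_\infty+\|\nabla f_0\|_1\le e^{\sqrt k}$. Gronwall's lemma then gives $\|f\|_\infty\le e^{C\sqrt k}$. The measure $(|a|+|b|)\dd v\dd\theta\dd a\dd b$ is invariant under the symmetries of the rectangle. Using the Gaussian bound for $|v|\ge\sqrt k$, we get
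\[
\frac{\mathrm d}{\mathrm dt}\|\tilde f-f\|_1\le C(\varpi+\sqrt k)\|\tilde f-f\|_1+e^{-ck}.
\]
Hence $\|\tilde f-f\|_1\le e^{-ck}$, and by interpolation $I|\tilde f-f|\le e^{-ck}$.

Write \eqref{eq} as $\p_tf=\mathsf Vf+\mathsf R$, with $\mathsf R=G(f,f)+S(f,f,f)\ge0$. By \eqref{carl}, $\mathsf V$ and $\mathsf R$ oscillate by at most $e^{-ck}$ on $B_x$. They are bounded there by the estimates of Section~\ref{sec:coll}, since $A_j\le e$ for $j>n$. Solving this linear equation gives the result.
\end{proof}

\begin{lem}\label{lem:fourth}
For $k>k_0$ there is a constant $0\le b_k\lesssim1$ such that, for $x\in\cN_k$,
\[
S_x=\Gamma_x\big(b_k+O(k^{-\infty}+r^{1/2}A_k)\big)\quad\text{on }[\bar t_k,t_{10k}]\times Z_x .
\]
\end{lem}

\begin{proof}
Let $d=i(2\mu+1)x$ and $s=|v-d|$. By Lemma~\ref{lem:early}, $f(\bar t_k)=b_k+O(k^{-\infty})$ on $B_d$. By \eqref{H2} and Proposition~\ref{prp:red},
\[
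\p_tf=\cL f+O(1+\varrho_k+r^{2/3}A_k)\quad\text{on }B_d,
\]
where $\cL$ is the sum of the $\cL_y$ over $x$ and its parents. Also $f=O(1)$ on the part of $B_d$ where $s\ge r^{1/3}/2$. The operator $\cL$ has rate $\la1$ and jumps $\la r$. We compare $\pm(f-b_k)$ with $Cr^{-1/3}s$ plus the time integral of the errors. This gives $|f-b_k|\le O(k^{-\infty})+r^{1/2}A_k$ for $s\le r^{1/2}$. The third vertex in $S_x$ lies in this disc.
\end{proof}

The next result says that the needles reproduce their shape.

\begin{prp}[Shape of the needles]\label{prp:shape}
Let $x\in\cN_k$ and $t_k<T$. There are numbers $c_k\asymp1$, $\eps_k'\asymp\eps_k$ and $\ell_k,w_k$ with
\begin{equation}\label{sizes}
w_k\asymp|z|^kr_{k-1}r_k\asymp|z|^k\ell_{k-1}\ell_k
\end{equation}
such that the following holds for $t_k\le t\le t_{10k}$. Put $y=(\xi/\ell_k,\zeta/w_k)$ and $Q_k=\{|y_1|,|y_2|\le k^{4/5}\}$. Outside $Q_k$ we have $F_x\le A_ke^{-k^{3/2}}$. In $Q_k$,
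\begin{equation}\label{shape}
F_x=c_kA_k\,e^{-\Psi(t,y)}\big(1+\eps_k'\chi_k(\zeta/p_k)\big)\exp\Big(\int_0^tK_x\dd t'+O(k^3\delta_k^2)\Big),
\end{equation}
where
\begin{equation}\label{gauss}
|\nabla_y\Psi|\le k^2,\qquad |\Psi-\kappa_1y_1^2-\kappa_2y_2^2-\kappa_3y_1y_2|\le k^{-7/4}(1+|y|^4).
\end{equation}
Here $\kappa_1(t),\kappa_2(t)\in[1,4]$, $|\kappa_3(t)|\le1/k$, and $\kappa_1$ is nondecreasing. On the same interval,
\begin{equation}\label{rate}
\Lambda_{k+1}'\asymp\gamma_k:=A_k^2\ell_k^2w_k .
\end{equation}
Finally, for every $k>k_0$ and $x\in\cN_k$, whether or not $t_k<T$,
\begin{equation}\label{pump}
\Gamma_x\le\Lambda_k'\one_{Z_x'}+\varrho_k'(t)\quad\text{on }[0,T]\times B_x,\qquad\text{with }\int_0^T\varrho_k'\le k^{-2}.
\end{equation}
\end{prp}

Note that \eqref{sizes} gives $C^{-k}\le\ell_k/r_k\le C^k$. Hence $\ell_k/\ell_{k-1}=n_k^{-1+o(1)}$ and $p_k/w_k=n_k^{-2+o(1)}$.

\begin{proof}
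For $k=k_0$, Proposition~\ref{prp:red}(3) and Lemma~\ref{lem:inc} give $\p_tf=(K_x+V)f+O(r^{1/2}A_k)$ on $Z_x$. The claims on $F_x$ follow from \eqref{datum}, with $\Psi=|y|^2$.

Assume the claims on the needles of level $k$, and let $x\in\cN_{k+1}$. For $t<t_k$ and for $t>t_{10k}$, the time integral of $\sup\Gamma_x$ is $O(k^{-\infty})$, by (E1) and \eqref{H1}. So we compute $\Gamma_x$ for $t_k\le t\le t_{10k}$. The parts of the parents outside $Q_k$ contribute $O(k^{-\infty})\gamma_k$, and we discard them.

Let $E$ be $e^{-\Psi}$ multiplied by a Lipschitz cutoff which vanishes outside $Q_k$ and equals $1$ at distance at least $1$ from its complement. Put
\[
F^\circ=c_kA_kE\,\big(1+\eps_k'\chi_k(\zeta/p_k)\big).
\]
By \eqref{H3} each parent equals $F^\circ(1+O(\delta_k))$, up to terms of the size just discarded.

\step{Step 1: Reduction to a correlation.} We use the frame with origin $x$ and axes $e_{zx}$, $e_{izx}$. The parents are at $(a_0,0)$ and $(0,\lambda a_0)$, where $a_0\asymp|z|^{-k}$. In terms of the coordinates attached to the parents,
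\[
v=(X,Y),\qquad v_1=(a_0+\xi_1,\zeta_1),\qquad v_2=(-\zeta_2,\lambda a_0+\xi_2).
\]
For $|v-x|\le2P_{k+1}r_{k+1}$, the condition $v_1-v\perp v_2-v$ gives $\zeta_2=\lambda\zeta_1+\tau$ up to an error $\la r^3$, where
\[
\tau=\tau_0-\frac Y{a_0}(\xi_2-\lambda\xi_1),\qquad\tau_0=-X-Y\frac{\lambda a_0-Y}{a_0-X}.
\]
The measure of integration is $(1+\lambda+O(r^{1/2}))\dd\xi_1\dd\xi_2\dd\zeta_1$. Define
\[
\cB(\phi,\phi')=2(1+\lambda)\int\phi(\xi_1,\zeta)\,\phi'(\xi_2,\lambda\zeta+\tau)\dd\xi_1\dd\xi_2\dd\zeta .
\]
Then $2G(\phi,\phi')=\cB(\phi,\phi')+O(k^{-\infty})\gamma_k$ if one factor is $F^\circ$ and the other is $O(A_k)$ and supported in $Q_k$. Writing $F$ for the common profile of the parents, bilinearity gives
\begin{equation}\label{newton}
\Gamma_x=\Gamma^\circ+O(\delta_k^2\gamma_k),\qquad \Gamma^\circ:=\cB(F,F^\circ)+\cB(F^\circ,F)-\cB(F^\circ,F^\circ).
\end{equation}
In particular $\Gamma_x=\cB(F^\circ,F^\circ)+O(\delta_k\gamma_k)$. We integrate by parts in $\zeta$ and use Lemma~\ref{lem:code} and \eqref{gauss}. The relative error is $k^C(p_k/w_k)^{1/2}$, so
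\begin{equation}\label{holo}
\Gamma_x=2(1+\lambda)c_k^2A_k^2\int E(\xi_1,\zeta)E(\xi_2,\lambda\zeta+\tau)\big(1+\eps_k'^2\varkappa(\tau/p_k)\big)\dd\xi_1\dd\xi_2\dd\zeta+O(\delta_k\gamma_k).
\end{equation}
At $v=x$ we have $\tau=0$, and \eqref{rate} follows.

\step{Step 2: The peak.} Write $\tau/p_k=\sigma_2-\sigma_1\Xi$, where
\[
\sigma=\Big(\frac{Y\ell_k}{a_0p_k},\frac{\tau_0}{p_k}\Big),\qquad\Xi=\frac{\xi_2-\lambda\xi_1}{\ell_k}.
\]
Suppose first that $|\sigma|\le n_k^{1/10}$. Then $|v-x|\le C^kn_k^{1/10}r_{k+1}$. The axis of $x$ is $\{X+\lambda Y=0\}$, so in the coordinates $(\xi,\zeta)$ attached to $x$,
\begin{equation}\label{lin}
\sigma=-\Big(c'\frac{\xi\ell_k}{a_0p_k},\ c''\frac\zeta{p_k}\Big)+O(n_k^{-1/2}),
\end{equation}
with $c',c''>0$ depending only on $\mu$. Moreover $|\tau|\le w_k/n_k$, so $\tau$ can be dropped from the argument of $E$. Let $\EE$ be the expectation with respect to the density proportional to $E(\xi_1,\zeta)E(\xi_2,\lambda\zeta)$, and let $\bar\eps=\eps_k'^2/(1+\eps_k'^2\varkappa(0))$. Then \eqref{holo} becomes
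\begin{equation}\label{peak}
\Gamma_x(v)/\Gamma_x(x)=1-\bar\eps\,\EE\big[\varkappa(0)-\varkappa(\sigma_2-\sigma_1\Xi)\big]+O(\delta_k).
\end{equation}
By \eqref{gauss}, $E$ is close to a centered Gaussian. Therefore $\Xi$ has bounded density and bounded fourth moment, and
\begin{equation}\label{mom}
\EE\,\Xi=O(k^{-7/4}),\qquad\EE\,\Xi^2=\frac{1+\lambda^2}{2\kappa_1}+O(1/k).
\end{equation}
Thus the expectation in \eqref{peak} is $\asymp\min(|\sigma|^2,1)$. It also equals
\begin{equation}\label{taylor}
\tfrac12|\varkappa''(0)|\,\EE(\sigma_2-\sigma_1\Xi)^2+O(|\sigma|^4).
\end{equation}

Suppose now that $|\sigma|\ge n_k^{1/10}$. Since $|\Xi|\le k$, the factor $\varkappa$ in \eqref{holo} vanishes unless $|\sigma_1|\ge n_k^{1/20}$ and $\Xi$ lies in an interval of length $C/|\sigma_1|$. Its contribution is $O(k^{-\infty})\gamma_k$. Furthermore $E$ differs from $e^{-\kappa_1y_1^2-\kappa_2y_2^2}$ by $O(k^{-1}e^{-|y|^2/2})$, and for this Gaussian the integral in $\zeta$ is largest at $\tau=0$. Since $1/k\ll\eps_k^2$, we conclude that in both cases
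\begin{equation}\label{drop}
\Gamma_x(v)/\Gamma_x(x)\le1-c\eps_k^2\min(|\sigma|^2,1)+C\delta_k\quad\text{on }Z_x .
\end{equation}

Let $v\in B_x\setminus Z_x'$. If $|v-x|\le P_{k+1}r_{k+1}/2$, then $|\tau|\gtrsim P_{k+1}^3r_{k+1}^2\gg kw_k$, and the sets $Q_k$ do not contribute. Otherwise $v$ is at distance $\gtrsim P_{k+1}r_{k+1}$ from the axis of one parent. The lines from $v$ cross its set $Q_k$ at an angle at least of that size, and \eqref{carl} gives a contribution at most $P_k^{-1/2}\gamma_k$. Together with \eqref{drop} and $\Lambda_{k+1}\le3L_{k+1}$, this proves \eqref{pump} at level $k+1$.

\step{Step 3: Exponentiation.} Assume $t_{k+1}<T$, and let $u=1+b_{k+1}+f$. By (E2), $|K_x|\la r^2A_{k+1}$. Proposition~\ref{prp:red}(3) and Lemma~\ref{lem:fourth} then give, on $[\bar t_{k+1},t_{10k+10}]\times Z_x$,
\[
\p_tu=\big((1+O(k^{-\infty}))\Gamma_x+K_x+O(1+\varrho_{k+1})\big)u+O(r^{1/3}A_{k+1}).
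\]
By \eqref{pump} and \eqref{H3}, the propagator of this equation from $t'$ to $t$ is at most $CA_{k+1}(t)/A_{k+1}(t')$. As $T-\bar t_{k+1}=O(k^{-\infty})$, we get
\begin{equation}\label{duh}
u(t)=u(\bar t_{k+1})\exp\Big(\int_0^t(\Gamma_x+K_x)\dd t'+O(k^{-\infty})\Big)+O(r^{1/3}A_{k+1}).
\end{equation}
By Lemma~\ref{lem:early} and \eqref{datum}, $u(\bar t_{k+1})\asymp1$ on $Z_x$. On $Z_x'$ it equals $c_{k+1}(1+\eps_{k+1}'\chi_{k+1})+O(k^{-\infty})$, which defines $c_{k+1}$ and $\eps_{k+1}'$.

Let $\Psi$ be the integral of $\Gamma_x(x)-\Gamma^\circ(v)$ over $[t_k,\min(t,t_{10k})]$, where in $\Gamma^\circ$ we replace $\sigma$ by the linear part of \eqref{lin}. Each term of $\Gamma^\circ$ contains a factor $F^\circ$, on which the dependence on $\tau$ can be placed. Hence $|\nabla_\sigma\Gamma^\circ|\lesssim\gamma_k$, and by \eqref{newton},
\begin{equation}\label{expo}
\int_0^t\Gamma_x\dd t'=\Lambda_{k+1}-\Psi+O(L_k\delta_k^2)\qquad\text{for }|\sigma|\le1 .
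\end{equation}
By \eqref{peak} and \eqref{taylor}, $\Psi$ equals the quadratic form
\[
\tfrac12\bar\eps\,|\varkappa''(0)|\int\Lambda_{k+1}'\,\EE(\sigma_2-\sigma_1\Xi)^2\dd t'
\]
up to an error $O(L_k\delta_k+\eps_k^2L_k|\sigma|^4)$. We \emph{define} $\ell_{k+1}$ and $w_{k+1}$ by requiring that, in the variables $y$, both diagonal coefficients of this form equal $1$ at $t=t_{k+1}$. Then
\[
w_{k+1}\asymp\frac{p_k}{\eps_kL_k^{1/2}},\qquad \ell_{k+1}\asymp\frac{a_0w_{k+1}}{\ell_k},
\]
which is \eqref{sizes}. The linear part of $\sigma$ has modulus $\asymp|y|/(\eps_kL_k^{1/2})$.

The form has nondecreasing diagonal coefficients. They stay below $4$, because $\Lambda_{k+1}\le3L_{k+1}$ and $\EE\,\Xi^2$ is nonincreasing up to $O(1/k)$. Its mixed coefficient is $O(k^{-7/4})$ by \eqref{mom}. Since $\eps_k^2L_k\ge k^{9/5}$, we obtain \eqref{gauss} at level $k+1$. The bounds in \eqref{gauss} are explicit, so no constant grows along the induction.

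In $Q_{k+1}$ we have $e^{-\Psi}\ge r^{o(1)}$, so \eqref{duh} and \eqref{expo} give \eqref{shape}. Outside $Q_{k+1}$, \eqref{lin} and \eqref{drop} give $\int_0^t\Gamma_x\le\Lambda_{k+1}-ck^{8/5}$, and the bound on $F_x$ follows from \eqref{duh}.
\end{proof}

If $t_k<T$, we use the notation $\gamma_k=A_k^2\ell_k^2w_k$ and $M_k=A_k\ell_kw_k$ at all times. By \eqref{H1} and (E1), the integrals of $\gamma_k$ and $\Lambda_{k+1}'$ outside $[t_k,t_{10k}]$ are $O(k^{-\infty})$. Hence \eqref{rate} gives, for $0\le t'\le t\le T$,
\begin{equation}\label{clock}
c\int_{t'}^t\gamma_k-1\le\Lambda_{k+1}(t)-\Lambda_{k+1}(t')\le C\int_{t'}^t\gamma_k+1,\qquad\text{and so}\quad\int_0^T\gamma_k\lesssim L_k .
\end{equation}

Each collision which feeds a needle also sends a particle to the opposite vertex of \eqref{rect}. These particles act back on the needle with gain and loss rates as large as $\gamma_k$. We now show that the two rates almost cancel.

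\begin{lem}[Back reaction]\label{lem:back}
If $m_*$ is a large enough constant, then $\int_0^T\sup_{B_x}|K_x|\dd t\le\delta_k/2$ for all $x\in\cN_k$.
\end{lem}

\begin{proof}
In this proof the exponents in $k^C$ do not depend on $m_*$. By (E2) and \eqref{H1}, the times outside $[t_k,t_{10k-10}]$ contribute $O(k^{-\infty})$.

\step{Step 1: The halo at $d=i(2\mu+1)x$.} We claim that for $t_k\le t\le t_{10k-10}$,
\begin{equation}\label{debris}
H_d\le\frac{k^CM_k}{(\ell_{k-1}+s)^2}+Cr^{-1/10},\qquad s=|v-d| .
\end{equation}
By \eqref{H2} we have $f\le r^{-1/10}$ on $B_d$ at time $t_k$ if $k>k_0$. The same holds for $k=k_0$ by \eqref{datum}, and at all times for $s\ge r^{1/3}/2$.

In $D_d$ fix the vertex in $Z_x$. The circle crosses the parents transversally, so Proposition~\ref{prp:shape} gives $D_d\le k^C\gamma_{k-1}M_k(\ell_{k-1}+s)^{-2}$. The operators $\cL_y$ acting on $B_d$ are those of $x$ and its parents. The parts of these needles in the sets $Q$ produce jumps of length at most $k\ell_{k-1}$, at a rate $\lesssim\gamma_{k-1}+\gamma_k$. The other parts produce jumps of length at most $P^Cr$, at a rate whose time integral is at most $P^Ce^{-k^{3/2}}$. Hence $\phi=(k^5\ell_{k-1}+s)^{-2}$ satisfies $\int\sup(\cL_y\phi/\phi)\dd t\le1$ by \eqref{clock}. Also $h_d\le U^2M_k\phi$. The maximum principle for \eqref{red} now gives \eqref{debris}.

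The second term in \eqref{debris} has curve integrals at most $r^{1/5}$, so it contributes $O(k^{-\infty})$ to $K_x$. We discard it, together with the part of $F_x$ outside $Q_k$.

\step{Step 2: The terms of level $k+1$.} For $t<t_{k+1}$ the terms of $K_x$ involving $\cN_{k+1}$ or $\cD_{k+1}$ are $\la\alpha_{k+1}\le r$. Afterwards we fix the vertex of level $k+1$. Curve integrals of a needle of level $k$ are $\lesssim M_k/w_k$, so these terms are at most
\[
k^CM_{k+1}M_k/w_k=k^C(\gamma_k\gamma_{k+1})^{1/2}(w_{k+1}/w_k)^{1/2}.
\]
By \eqref{clock} their time integral is $O(k^{-\infty})$.

\step{Step 3: The main term.} For bounded $\phi$ supported in $Q=Q_k$, regard
\[
\cK\phi=(M_k\ell_k)^{-1}(G-J)(\phi,H_d)
\]
as a function of $y$. What remains of $K_x$ is $2\gamma_k\cK(F_x\one_Q/A_k)$. We prove that
\begin{gather}
|\cK\phi(y)|\le k^C\int_Q|\phi(y')|\big(|y-y'|^{-1}+n_k^{-1/2}\big)\dd y',\label{K1}\\
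\|\cK\phi\|_{L^2(Q)}\le n_k^{-c}\|\phi\|_\infty,\qquad \sup_{B_x}|\cK(F^\circ/A_k)|\le n_k^{-c}.\label{K2}
\end{gather}

To prove \eqref{K1}, fix $v_1$, and let $\omega$ be the angle between $v_1-v$ and the axis of $x$. By \eqref{debris} the line integrals of $H_d$ are at most $k^CM_k/\ell_{k-1}$. If $|v-x|\le\ell_{k-1}$, they are at most $k^CM_k/(\ell_{k-1}+|z|^{-k}|\sin\omega|)$. The weight is $\asymp|z|^{-k}/|v_1-v|$, and $w_k/\ell_k\asymp|z|^k\ell_{k-1}$. This gives the first term of the kernel for $|v-x|\le\ell_{k-1}$, and the second term otherwise.

For \eqref{K2}, fix instead the vertex $u\in B_d$. In $G$ the vertex $v_1$ runs along the line through $v$ perpendicular to $u-v$. In $J$ it runs along the circle with diameter $[v,u]$, which is tangent to that line. Both weights are $1+O(r^{1/4})$. So, up to $O(r^{1/5}\|\phi\|_\infty)$,
\[
\cK\phi=M_k^{-1}\int H_d(u)\,\Delta_u\phi\dd u,\qquad\Delta_u\phi(y)=\int_{\text{line}}\phi\dd y_1'-\int_{\text{circle}}\phi\dd y_1' .
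\]
Let $\nu_u$ be the slope of $(u-x)^\perp$ in the variables $y$, so that $|\nu_u|\asymp|(u-d)\cdot e_x|/\ell_{k-1}$. By \eqref{debris}, the image of $M_k^{-1}H_d\dd u$ under $\nu_u$ has mass and density at most $k^C$.

Let $N$ be a small fixed power of $n_k$. By \eqref{K1} we may assume $|y|\le N$. The points $u$ with $|\nu_u|\le1/N$ contribute at most $k^C\|\phi\|_\infty/N$. So do those with $|\nu_u|\ge N$, since their curves leave $Q$ quickly. For the other $u$, the estimate $|z|^k\ell_k^2/w_k\asymp\ell_k/\ell_{k-1}$ shows that both curves are graphs
\begin{equation}\label{graph}
y_2'=y_2+\nu_u(y_1'-y_1)+O(n_k^{-1/2}),
\end{equation}
with the error measured in $\mathcal C^1$ as a function of $(y,y_1')$.

The contributions of $E$ to the two curve integrals therefore agree up to $k^Cn_k^{-1/2}$. In the contribution of $E\chi_k$ we take $y_2'$ as variable and use Lemma~\ref{lem:code}. It is at most $N^Cn_k^{-1/2}$ on each curve. This proves the second bound in \eqref{K2}.

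For the first, expand $\|\cK\phi\|_{L^2(Q)}^2$ as an integral over pairs $u,u'$. Discard the pairs with $|\nu_u-\nu_{u'}|\le1/N$, which have mass at most $k^C/N$. Now $\int_Q\Delta_u\phi\,\Delta_{u'}\phi\dd y$ is an alternating sum of four integrals $\int\phi(y')\phi(y'')\dd y\dd y_1'\dd y_1''$. Fix $y_1'$ and $y_1''$. By \eqref{graph}, the four maps $y\mapsto(y_2',y_2'')$ are within $O(n_k^{-1/2})$ in $\mathcal C^1$ of the same affine map, whose determinant is $\pm(\nu_u-\nu_{u'})$. After this change of variables the four integrals agree up to $N^Cn_k^{-1/2}\|\phi\|_\infty^2$. This proves \eqref{K2}.

\step{Step 4: Conclusion.} By the first bound in \eqref{K2} and by \eqref{clock}, the function $\int_0^tK_x$ is $O(k^{-\infty})$ in $L^2(Q)$. It is bounded by \eqref{H3}, so it is also $O(k^{-\infty})$ in $L^3(Q)$. Then \eqref{shape} gives $\|F_x-F^\circ\|_{L^3(Q)}\le k^C\delta_k^2A_k$. We apply \eqref{K1} to this difference and the second bound in \eqref{K2} to $F^\circ$. The result is
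\[
\int_0^T\sup_{B_x}|K_x|\dd t\le k^C\delta_k^2+O(k^{-\infty}),
\]
and it suffices to take $m_*>C$.
\end{proof}

\section{Proof of the blow-up theorem}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Lemma~\ref{lem:back} improves \eqref{H3}. We now improve the other two assumptions.

\step{Step 1: Improvement of \eqref{H2}.} Let
\[
\tilde h_x=\Big(\frac{\vartheta_x\alpha_kr}{(U^{1/4}r+s)^2}-r^{1/4}\Big)_+,\qquad
W=\frac14\Big(g+\sum_x\tilde h_x+\sum_k\sum_{x\in\cN_k}P_kA_k\psi_x\Big).
\]
Then $\tilde h_x\le h_x\le U^{1/2}(\tilde h_x+r^{1/4})$, and every term of $W$ is nondecreasing in time. We regard \eqref{red} as a linear equation for $f$, with given coefficients and sources. We claim that its right-hand side, evaluated at $W$, is at most $\p_tW+\varpi(t)W$, where $\int_0^T\varpi\to0$ as $k_0\to\infty$.

The terms $C\jv g$ are at most $\frac14\p_tg+Cg$, and $T\to0$. The rest of $VW$ and $R$, and the terms $D_d$ and $K_xW$, are of the form $\varpi W$. This follows from Proposition~\ref{prp:red}, \eqref{time} and \eqref{H3}.

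The amplification terms are at most $\Gamma_x(C+W)$, plus a negligible term. By \eqref{pump} we only need to consider $\Lambda_k'(C+W)$ on $Z_x'$. There $C+W\le\frac14P_kA_k+CW/P_k$. The first part is absorbed by $\p_tW$, and $\sum_k\Lambda_k/P_k$ is small.

Consider finally $\cL_yW$ for $y\in\cN_j$. Its rate is at most $P_j^C\alpha_j^2$. A jump changes $g$, and the terms of $W$ of level below $j/1000$, by at most $r_j^{1/2}g$. For large $v$ this uses $|v_2|^2-|v|^2=|v_3|^2-|v_1|^2$. If $x$ faces $y$, a jump changes $\tilde h_x$ by at most $P^CU^{-1/4}(\tilde h_x+r^{1/4})$. For all other terms of $W$ we drop the loss part and use Proposition~\ref{prp:red}(2).

This proves the claim. Since $f_0\le W(0)$, the maximum principle gives $f\le e^{\int\varpi}W\le2W$. This is \eqref{H2} with a factor $1/2$.

\step{Step 2: Improvement of \eqref{H1}.} Each $\gamma_k$ is nondecreasing, and $\gamma_{k+1}$ is a constant multiple of $e^{2\Lambda_{k+1}}$. Let $t_{k+1}\le t\le T$, with $t_{k+1}<T$. By \eqref{clock} we have $t\ge1/\gamma_k(t)$, and $\gamma_{k+1}\gtrsim\gamma_{k+1}(t)$ on $[t-1/\gamma_k(t),t]$. As $\int_0^T\gamma_{k+1}\lesssim L_{k+1}$, it follows that $\gamma_{k+1}(t)\lesssim L_{k+1}\gamma_k(t)$. Starting from $\gamma_{k_0}=\Pi_{k_0}$, we get $\gamma_k\le C^k\Pi_k$. Hence $\alpha_k^2\le C^k\Pi_k\le P_k\Pi_k/2$. If $t_k=T$ this bound is trivial.

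In the other direction, let $\bar\gamma_k=\gamma_k(t_{k+1})$. If $t_{k+2}<T$, then \eqref{clock} gives $\gamma_{k+1}(t)\lesssim\bar\gamma_{k+1}e^{-c\bar\gamma_k(t_{k+2}-t)}$ on $[t_{k+1},t_{k+2}]$. Integrating, and using \eqref{clock} again, we find $L_{k+2}\lesssim\bar\gamma_{k+1}/\bar\gamma_k$. Thus
\begin{equation}\label{lower}
\bar\gamma_k\ge C^{-k}\Pi_k\qquad\text{whenever }t_{k+1}<T .
\end{equation}
Since $(T-t_{k+1})\bar\gamma_k\lesssim L_k$, we obtain $T-t_{k+1}\le P_{k+1}/(2\Pi_{k+1})$. In the same way $T\,\Pi_{k_0}\lesssim L_{k_0}$ improves the bound for $k=k_0$.

\step{Step 3: Conclusion.} On a compact subinterval of $[0,T^*)$ the solution is bounded, so $|\Gamma_x|+|K_x|\le Cr_k^{1/3}$ there, with $C$ depending on the subinterval. Hence \eqref{H1} and \eqref{H3} are automatic for all but finitely many $k$. Also $|f(t)-f(T)|\le C\sqrt{t-T}\,g(t)$ for $t$ slightly larger than $T$, by the proof of Lemma~\ref{lem:local}. So \eqref{H1}--\eqref{H3} hold for small $T$, and the improved bounds on $[0,T]$ imply the original ones on a longer interval. By continuity they hold for every $T<T^*$.

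In particular $T^*\le P_{k_0}/\Pi_{k_0}$, which is less than $\min(\delta,1)$ for large $k_0$. Assertion (2) follows from \eqref{H1} and \eqref{H2}, since the terms of level $k$ have $L^q$ norm $\la r_k^{3/q-2}$.

Every $\Lambda_n$ reaches $L_n$ before $T^*$. Otherwise $\sup_v\cR(f,f)$ would be integrable up to $T^*$, by Lemma~\ref{lem:pair} and \eqref{order}. Then $f$ would stay bounded, and since $f\le g$ for $|v|\ge1$ this would contradict Lemma~\ref{lem:local}. So $t_k\to T^*$.

For $t_{k+1}\le t\le t_{k+2}$, \eqref{lower} gives $A_k\ge r_k^{-2+o(1)}$, and \eqref{shape} gives $\|f(t)\|_q\ge r_k^{3/q-2+o(1)}$. On the other hand $T^*-t\ge t_{k+3}-t_{k+2}\ge k^{-Ck}$, by (E1) and \eqref{order}. This proves (1).
\end{proof}

\section{Global solutions for grazing collisions}\label{sec:landau}

In dimension $2$ the Landau equation \eqref{LB} reads
\begin{equation}\label{landau}
\p_tf=\dv\big(\mathsf A\nabla f+\mathsf b\,f(1+f)\big),\qquad\mathsf A=\mathsf a*(f+f^2),\qquad\mathsf b=(|v|^\gamma v)*f .
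\end{equation}
Its entropy is $\int\mathsf s(f)\dd v$, where $\mathsf s(f)=(1+f)\log(1+f)-f\log f$. The notation of this section is independent of the previous ones.

\begin{thm}[Global solutions of the Landau equation]\label{thm:landau}
Let $0\le\gamma\le1$. Let $f_0\ge0$ be nonzero, with $\jv^nf_0\in L^\infty(\R^2)$ for all $n$. There is a unique non-negative global solution of \eqref{landau} such that, for all $n$ and $T$,
\[
\jv^nf\in L^\infty((0,T)\times\R^2)\cap L^2(0,T;H^1)\cap\mathcal C([0,T];L^2).
\]
It is classical for $t>0$ and satisfies
\begin{equation}\label{Linf}
\|f(t)\|_\infty\le C\big(1+e^{-ct}\|f_0\|_\infty\big),
\end{equation}
where $C,c>0$ depend only on the mass, energy and entropy of $f_0$. As $t\to\infty$, $f(t)$ converges in $L^1$ to the Bose-Einstein distribution with the same mass, momentum and energy.
\end{thm}

\begin{rem}
The point is the bound \eqref{Linf}, which needs no smallness. We compare the level sets of $f$ with those of a radial profile, in the spirit of the symmetrization method for chemotaxis \cite{DNR}. As in \cite{CCLR}, the argument works because in two dimensions the mass of this profile diverges logarithmically with its height. The ellipticity estimate adapts that of Desvillettes and Villani \cite{DV}.
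\end{rem}

\begin{proof}
Let $M$ be the mass of $f_0$.

\step{Step 1: The coefficients.} Let $f$ have bounded mass and energy, and entropy bounded below by a positive number. Since $\mathsf s(f)\le Cf^{3/4}$, H\"older's inequality shows that little entropy lies outside a large disc, or in the intersection of that disc with a thin strip. So there are $R,\eta,c>0$ such that $f$ has mass at least $c$ in $\{|v|\le R\}$ outside any strip of width $2\eta$. For a unit vector $e$ we have $e\cdot\mathsf a(u)e=|u|^\gamma|e\wedge u|^2$. Taking the strip through $v$ in the direction $e$, we get
\begin{equation}\label{ell}
\mathsf A\ge c_0\jv^\gamma\,\mathrm{Id},\qquad 0\le\dv\mathsf b=(2+\gamma)|v|^\gamma*f\le K\jv^\gamma .
\end{equation}
Let $\phi=\jv^{-n}$ with $n\ge20$, and $E_3=\int(f+f^2)\jv^3$. From $\mathsf a(v-v_*)v=\mathsf a(v-v_*)v_*$ and $\mathsf b\cdot v=M|v|^{2+\gamma}+O(\jv^{1+\gamma})$ we find
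\begin{equation}\label{barrier}
\dv(\mathsf A\nabla\phi)\le C_n\big(\jv^{\gamma-1}+E_3\jv^{-2}\big)\phi,\qquad
\dv(\mathsf b\phi)\le\big(C_n\jv^{\gamma-1}-M\jv^\gamma\big)\phi,
\end{equation}
where $C_n$ depends on $\int(f+f^2)\jv^2$.

\step{Step 2: Local theory.} Let $N_0=\|\jv^{20}f_0\|_\infty$. Consider the closed convex set of $h\in L^2((0,T)\times\R^2)$ with $0\le h\le2N_0\jv^{-20}$ and $\|h(t)-f_0\|_{H^{-1}}\le\eta'$. For small $\eta'$ the lower bound on the mass outside strips persists, so the coefficients computed from $h$ satisfy \eqref{ell}. With these coefficients frozen, we solve the Dirichlet problem for \eqref{landau} on large discs \cite[Chapter~V]{LSU} and let the radius tend to infinity.

By \eqref{barrier}, $N_0e^{Ct}\jv^{-20}$ is a supersolution for a short time, and the higher decay rates propagate in the same way. The energy estimate then bounds every $\jv^nf$ in $L^2(0,T;H^1)$, and $\p_tf$ in $L^2(0,T;H^{-1})$.

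The difference $u=f-\tilde f$ of two solutions satisfies, with $w=\jv^{20}$,
\[
\frac{\mathrm d}{\mathrm dt}\int u^2w\le C\big(1+\|\jv^{13}\nabla\tilde f\|_2^2\big)\int u^2w .
\]
Indeed $\nabla w\cdot\mathsf A\nabla w\le Cw^2$ and $w\dv\mathsf b-\mathsf b\cdot\nabla w\le Cw$, the field $(f+\tilde f)\mathsf b$ is bounded, and the differences of the coefficients are at most $C\jv^3(\int u^2w)^{1/2}$. This gives uniqueness, both for the frozen and for the full equation. For small $T$ the map $h\mapsto f$ is thus a continuous and compact map of our set into itself. Schauder's theorem gives a solution, which can be continued as long as $\jv^{20}f$ stays bounded and its mass, energy and entropy are controlled.

The interior H\"older and Schauder estimates \cite{LSU} show that $f$ is classical for $t>0$. The weak formulation gives the conservation laws. Testing with $\log\frac{f+\epsilon}{1+f}$ and letting $\epsilon\to0$ gives the $H$-theorem. So \eqref{ell} holds with constants independent of time.

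\step{Step 3: The bound \eqref{Linf}.} For a smooth bounded set $\Omega$ we have
\begin{equation}\label{iso}
\Big(\int_{\p\Omega}\jv^{\gamma/2}\Big)^2\ge c_1\int_\Omega\jv^\gamma .
\end{equation}
To see this, apply the embedding $BV\subset L^2$ to $\jv^{\gamma/2}\one_\Omega$, and control the gradient of the weight by means of $\dv(\jv^{\gamma/2-1}v)\ge\jv^{\gamma/2-1}$. Put $\theta=c_0c_1/(4K)$ and
\[
H(t)=e^{2+M/\theta}\big(1+e^{-Kt}\|f_0\|_\infty\big).
\]
For $s\ge1$ define
\[
m(t,s)=\int(f-s)_+\dd v,\qquad\bar m(t,s)=\theta\Big(\log\frac{H}s-1+\frac sH\Big)\one_{s\le H}.
\]
Then $m\le\bar m$ at $t=0$ and at $s=1$. We claim that $m\le\bar m$ everywhere, which gives $f\le H$.

Otherwise $m-\bar m$ reaches some positive value for the first time at a point $(t,s)$ with $t>0$ and $s>1$. The convex function $m(t,\cdot)$ is touched from above at $s$ by a $\mathcal C^1$ function, so it is differentiable there. Thus $\{f=s\}$ is a null set, and $\Omega=\{f>s\}$ has measure $-\p_s\bar m$. This measure is positive because $m>0$. So $s<H$ and $|\Omega|=\theta(1/s-1/H)$, and
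\begin{equation}\label{touch}
\int_\Omega\p_tf=\p_tm\ge\p_t\bar m=s|\Omega|H'/H\ge-Ks|\Omega| .
\end{equation}

Let $\rho(\sigma)=h^{-2}(h-|\sigma-s|)_+$ with $h$ small. Equation \eqref{landau} gives
\[
\int\rho(\sigma)\int_{\{f>\sigma\}}\p_tf\dd v\dd\sigma=-\int\rho(f)\nabla f\cdot\mathsf A\nabla f\dd v+\int\rho(\sigma)\sigma(1+\sigma)\int_{\{f>\sigma\}}\dv\mathsf b\dd v\dd\sigma .
\]
The integral $\int\rho(f)\dd v$ is the second difference quotient of $m(t,\cdot)$ at $s$. It is therefore at most $\p_s^2\bar m+o(1)=\theta/s^2+o(1)$. The Cauchy-Schwarz inequality and the coarea formula give
\[
\int\rho(f)\dd v\int\rho(f)\jv^\gamma|\nabla f|^2\dd v\ge\Big(\int\rho(\sigma)\int_{\{f=\sigma\}}\jv^{\gamma/2}\dd\sigma\Big)^2 .
\]
We use \eqref{ell} and \eqref{iso} and let $h\to0$. This yields
\[
\int_\Omega\p_tf\le\Big(2K-\frac{c_0c_1}\theta\Big)s^2\int_\Omega\jv^\gamma\le-2Ks^2|\Omega|,
\]
which contradicts \eqref{touch}.

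\step{Step 4: Global existence.} Let $N\ge1$ be the larger of $1$ and the supremum of $\jv^{20}f$ up to a given time. By \eqref{Linf} and the conservation of energy, splitting the integral at $|v|=N^{1/16}$ gives $E_3\le CN^{1/16}$. Apply \eqref{barrier} with $n=20$, and with $n=40$ for the quadratic term. It shows that every positive multiple of $\jv^{-20}$ is a supersolution for $|v|\ge CN^{1/32}$. Using \eqref{Linf} in the complementary disc, we get $N\le N_0+CN^{20/32}$. So $N$ is bounded independently of time, and the solution is global.

\step{Step 5: Convergence.} By Step 4 and interior regularity, $\{f(t):t\ge1\}$ is relatively compact in $\mathcal C^1_{\rm loc}\cap L^1(\jv^2\dd v)$. The entropy is bounded, so its production tends to $0$ along a sequence of times. Let $f_\infty$ be a limit along such a sequence, and $F=f_\infty/(1+f_\infty)$. Then
\[
(v-v_*)\wedge(F_*\nabla F-F\nabla F_*)=0\qquad\text{for all }v,v_* .
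\]
As for the classical Landau equation, this forces $\nabla\log F=\bar u-\beta v$ on $\{F>0\}$, for some constants $\bar u$ and $\beta$. So $F$ is a Maxwellian and $f_\infty$ is a Bose-Einstein distribution. By the strict concavity of $\mathsf s$, it is the only maximizer of the entropy with its mass, momentum and energy. Since the entropy of $f(t)$ is monotone, every limit point has this maximal entropy, and so equals $f_\infty$.
\end{proof}

\end{document}
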